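\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}

\newtheorem{thm}{\sc theorem}[section]
\newtheorem{dfn}[thm]{\sc definition}
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newtheorem{cor}{\sc corollary}
\newtheorem*{TA}{\sc theorem A}
\newtheorem*{TB}{\sc theorem B}
\newtheorem*{TC}{\sc theorem C}

\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\S{{\bf S}}
\def\D{{\bf D}}
\def\T{{\mathcal T}}
\def\A{{\mathcal A}}
\def\bun{b_1^{(2)}}

\begin{document}

\title{Realizing real analytic pseudo-groups of dimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compactly generated, real analytic pseudo-group on a $1$-manifold is the holonomy of a foliation on a compact manifold if and only if the isotropy groups of the orbits bounding its dead end components have vanishing first $L^2$-Betti number. The manifold can then be chosen of dimension $4$. In particular, compact generation does not imply realizability in the analytic class.
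\end{abstract}

\maketitle

The holonomy pseudo-group of a foliated compact manifold is \emph{compactly generated}. A.~Haefliger, who isolated this property, asked whether it characterizes such pseudo-groups \cite{hae1985,hae2002}.

In codimension one, the general results are due to G.~Meigniez. He found a smooth counterexample \cite{mei2010}. He then proved that a compactly generated pseudo-group is realizable in dimension $3$ if it is taut, and in dimension $4$ if the orbits bounding its dead end components have commutative isotropy groups \cite[theorems A and C]{mei2016}. The counterexample rests on a germ which is the identity on one side only, so it gives no information on the analytic case. Two questions are raised in \cite{mei2016}, the first one already in \cite{mei2010}. Is every compactly generated, real analytic pseudo-group of dimension $1$ realizable? Is every realizable pseudo-group of dimension $1$ realizable in dimension $4$?

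We solve the realization problem in the real analytic class. The answer to the first question is no. In this class, the answer to the second is yes.

\medbreak
We fix some conventions first; they follow \cite{mei2016}.

Equivalence: a compact foliated manifold \emph{realizes} a pseudo-group $(G,T)$ if its holonomy pseudo-group is Haefliger-equivalent to $G$.

Differentiability: a realization is tangentially smooth, and transversely of the same class as $G$. For real analytic $G$, it is thus a transversely analytic foliation of a smooth manifold.

Orientation: pseudo-groups preserve an orientation of $T$. Foliations are tangentially and transversely oriented.

Boundaries: $T$ may have a boundary. Each boundary component of a foliated manifold is either a leaf or transverse to the leaves. A realization with transverse boundary yields one without, in one more dimension \cite[introduction]{mei2016}.

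The orbits bounding dead end components are called \emph{essential} (see paragraph \ref{essential_sbs}). We write $G_t$ for the isotropy group at $t$, and $\bun$ for the first $L^2$-Betti number.

\begin{TA}
For a real analytic pseudo-group $G$ of dimension $1$, the following properties are equivalent.
\begin{enumerate}
\item $G$ is realizable by a foliated compact manifold.
\item $G$ is realizable by a foliated compact orientable $4$-manifold without transverse boundary.
\item $G$ is compactly generated, and $\bun(G_t)=0$ for every essential orbit $G(t)$.
\end{enumerate}
\end{TA}

The dimension $4$ is optimal, since a realization in dimension $3$ forces the essential isotropy groups to be commutative \cite[theorem B]{mei2016}. Both the failure and the success of (3) occur for noncommutative groups (paragraph \ref{examples_sbs}).

\begin{cor}\label{counter_cor}
There is a compactly generated, real analytic pseudo-group on a $1$-manifold without boundary which is not realizable in any dimension.
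\end{cor}

\begin{cor}\label{free_cor}
Let $G$ be compactly generated and real analytic, of dimension $1$. If no essential isotropy group contains a nonabelian free group, then $G$ is realizable in dimension $4$. This applies to all compactly generated projective pseudo-groups. If every essential isotropy group is generated by two elements, then $G$ is realizable if and only if none of them is free of rank $2$.
\end{cor}

A realization theorem for solvable isotropy groups, including the projective case, was announced at the end of the arXiv version of \cite{mei2010}. The sequel \cite{mei2016} proves the commutative case.

The necessity of (3) comes from the next theorem. It refines, under an extra hypothesis, the classical vanishing of the Euler characteristic of the boundary of a dead end component \cite{goo1975}. A foliation has \emph{one-sided holonomy} if the holonomy germ of some loop in an interior leaf is the identity on exactly one side. This never happens in the analytic class.

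\begin{TB}
Let $D$ be a compact connected manifold with a smooth foliation of codimension $1$, tangent to $\partial D$, whose transverse orientation points inward along all of $\partial D$. If there is no one-sided holonomy, then all the $L^2$-Betti numbers of the holonomy covering of each boundary leaf vanish.
\end{TB}

The geometric part of our construction works in every differentiability class. Call a germ at $t$ \emph{active} if it differs from the identity on each side of $t$ (there is only one side when $t\in\partial T$).

\begin{TC}
Let $G$ be a compactly generated pseudo-group of dimension $1$ and class $C^r$, $0\le r\le\infty$, with finitely many essential orbits. Assume that each essential isotropy group has generators $g_0,g_1,\dots,g_m$ such that $g_0$ is active, and such that each $g_k$ $(k\ge1)$ conjugates some active element of $\langle g_0,\dots,g_{k-1}\rangle$ into this same subgroup. Then $G$ is realizable by a foliated compact orientable $4$-manifold without transverse boundary.
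\end{TC}

The hypothesis holds as soon as the isotropy group has a commutative normal subgroup containing an active germ, and in particular when it is commutative. So, when the essential orbits are finite in number, theorem C extends \cite[theorem C]{mei2016}. The condition is a variant of the weak normality used in \cite{pt2011}.

\medbreak
Our method is as follows. To prove theorem B, we order the leaves of a covering at random, adapting the orders on trees of Dicks and \v Suni\'c \cite{ds2014}. A transverse flow then acts on $L^2$-chains by a strictly triangular operator. We conclude by a Szeg\H o-type argument, of the kind used by Linnell for orderable groups \cite{lin1992}.

For the converse, $\bun=0$ provides a matrix of relations which is invertible over the Malcev--Neumann series. (Series rings serve in a similar way to pass from $L^2$-acyclicity to geometry in Kielak's fibring theorem \cite{kie2020}.) The inverse matrix is \emph{grid-based}, a notion borrowed from transseries \cite{vdh2006}, so that it makes sense on an actual interval. Its truncations give relators which allow us to close up a foliated handlebody near each essential orbit. A relative version of Meigniez's surgery completes these local models into a realization.

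Outside the analytic class we obtain no characterization, and the question of the dimension $4$ remains open there.

\section{Preliminaries on pseudo-groups}

We refer to \cite[section 1]{mei2016} for pseudo-groups and Haefliger equivalences. Recall that $g\in G$ is \emph{extendable} if it is the restriction of some $\bar g\in G$ to a relatively compact subset of $Dom(\bar g)$. The pseudo-group is \emph{compactly generated} if, for some relatively compact open $T'\subset T$ meeting every orbit, $G\vert T'$ is generated by finitely many extendable elements. This then holds for every such $T'$, and the property is invariant under equivalence \cite{hae1985,hae2002}.

\subsection{Foliations over a pseudo-group}

A \emph{$G$-foliation} on a manifold $X$ is a foliation, tangent to $\partial X$, defined by local submersions to $T$, any two of which differ locally by an element of $G$. We call these submersions \emph{transverse coordinates}; the preimage of $\partial T$ is required to be the part of $\partial X$ in their domain. Each leaf lies over an orbit, and its holonomy group embeds into the isotropy group. We call $X$ \emph{faithful} over an orbit if exactly one leaf lies over it, and if the holonomy group of this leaf is the whole isotropy group.

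If every orbit has a leaf over it, then $G$ pulls back to an equivalent pseudo-group on any exhaustive transversal of $X$. This pullback contains the holonomy pseudo-group of $X$. When the two are equal, $X$ realizes $G$.

\subsection{Essential orbits}\label{essential_sbs}

A \emph{circuit} is a circle or a compact interval, endowed with a $G$-foliation by points. Circuits are obtained by gluing the positive loops, and the positive chains with both ends on $\partial T$, of \cite[paragraph 1.3]{mei2016}. An orbit is \emph{essential} if no circuit passes through it. The union $E$ of the essential orbits is closed in $T$.

\begin{lem}\label{essential_lem}
Let $G$ be compactly generated, and let $t\in E$.
\begin{enumerate}
\item $G(t)$ meets each interval of $T$ at most once, and $G_t$ is finitely generated.
\item If $G_t$ acts trivially on one side of $t$, then all the nearby points on this side are essential, with trivial isotropy.
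\item If $G$ is real analytic, then $G_t\neq1$, and there are only finitely many essential orbits.
\end{enumerate}
\end{lem}

\begin{proof}
(1) An arc joining two points of one orbit closes up into a circuit. Hence $G(t)\cap T'$ is finite. The germs of the generators at these points generate a groupoid with finitely many objects, whose isotropy groups are therefore finitely generated.

(2) By \cite[lemma 3.2]{mei2016}, the saturation of a small interval $[t,t']$ on this side is closed, and $G$ is equivalent on it to the trivial pseudo-group of $[t,t']$. A circuit through an interior point would have to run through the whole interval, hence through $t$.

(3) If $G_t\ne1$, then $t$ is isolated in $E$: a nontrivial analytic germ moves all the nearby points, and these are not essential by (1). So the set $E_0$ of essential points with trivial isotropy is closed. By (2), it is also open. Suppose that it is nonempty, and choose finitely many open intervals, relatively compact in $E_0$, which together meet all its orbits. Start from a point in one of them, travel to the upper end of this interval, jump along the orbit into one of the intervals, and so on. No end is visited twice, since $E_0$ meets no circuit. So we reach $\partial T$. The same holds downward, and we get a circuit in $E_0$, a contradiction. Thus $E$ is closed and discrete, and $E\cap T'$ is finite.
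\end{proof}

\subsection{$L^2$-Betti numbers and ordered groups}

Our reference for $L^2$-Betti numbers is \cite{luc2002}. Let $\Gamma$ be an infinite group with generators $g_0,\dots,g_m$. Its Cayley graph has an edge $e_i\gamma$ from $\gamma$ to $g_i\gamma$, for every $i$ and every $\gamma\in\Gamma$. The finite \emph{cycles} are the chains $\sum_ie_ia_i$ with $a_i\in\Q\Gamma$ and $\sum_i(g_i-1)a_i=0$. If $Z$ is their closed span in the space of $\ell^2$-chains, then
$$\bun(\Gamma)=m-\dim_\Gamma Z.$$

Assume now that $\Gamma$ has a bi-invariant total order $\prec$. The formal sums $\sum a_\gamma\gamma$ with rational coefficients, such that every nonempty subset of the support has a largest element, form the Malcev--Neumann division ring $\Q((\Gamma))$. We use the following known fact.

\smallbreak
\emph{The von Neumann rank of a matrix over $\Q\Gamma$ equals its rank over $\Q((\Gamma))$.}
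\smallbreak

Indeed, $\Gamma$ is locally indicable, so the first is the rank over a Hughes-free division ring \cite{jl2020}. The division ring generated by $\Q\Gamma$ in $\Q((\Gamma))$ is Hughes-free as well, and such a ring is unique \cite{hug1970}. See also \cite[section 3]{aos2023}.

\begin{lem}\label{rank_lem}
Let $\Gamma$ be bi-ordered, with $g_0\neq1$. Then $\bun(\Gamma)=0$ if and only if there are finite cycles $z_j=\sum_{i=0}^me_ia_{ij}$ $(1\le j\le m)$ such that the matrix $(a_{ij})_{1\le i,j\le m}$ is invertible over $\Q((\Gamma))$.
\end{lem}

\begin{proof}
The number $\dim_\Gamma Z$ is the supremum of the ranks of the finite families of cycles. Since $g_0-1$ is invertible in $\Q((\Gamma))$, this rank does not change when we discard the coefficients of $e_0$.
\end{proof}

\section{Proof of theorem B}

\subsection{A covering without closed transversal}

Let $N\subset\pi_1D$ be the normal subgroup generated by the loops which lie in leaves and have trivial holonomy. Let $\hat D$ be the corresponding covering, with group $\Pi=\pi_1D/N$.

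\begin{lem}\label{covering_lem}
The lifted foliation of $\hat D$ has no closed transversal. Each component of $\partial\hat D$ is the holonomy covering of a boundary leaf of $D$. The leaf space $\T$ of $Int(\hat D)$ is a connected oriented $1$-manifold, possibly non-Hausdorff, and each of its points separates it into two components.
\end{lem}

\begin{proof}
Suppose that a closed transversal of $D$ represents an element of $N$. It is killed by finitely many leafwise loops with trivial holonomy, which we may take in interior leaves. For $k$ large, embed these loops disjointly into the transverse boundary of $Int(D)\times\D^k$. Attach along each of them a leafwise $2$-handle times a small open transverse interval, and take the interior. The resulting foliated open manifold has the same holonomy as $Int(D)$, and it has a null-homotopic closed transversal. By Haefliger's theorem \cite{hae1958}, \cite[chapter 7]{can2000}, this implies one-sided holonomy, a contradiction.

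A leafwise loop with nontrivial holonomy is freely homotopic to a closed transversal, so it does not belong to $N$. This gives the second assertion.

In $\hat D$, a transverse arc meets each leaf at most once. So the leaves are closed, and $\T$ is a $1$-manifold. The intersection number with an interior leaf vanishes on leafwise loops, hence on $\pi_1\hat D=N$. Therefore this leaf separates.
\end{proof}

\subsection{Ordering the leaves}

The function $h$ below is the analogue for $\T$ of the rise index of \cite{ds2014}.

\begin{lem}\label{order_lem}
Let $S$ be a countable $\Pi$-set and let $\ell:S\to\T$ be equivariant. There is a random total order on $S$, with $\Pi$-invariant law, such that $\sigma<\tau$ whenever a positive arc of $\T$ leads from $\ell(\sigma)$ to $\ell(\tau)$.
\end{lem}

\begin{proof}
For distinct $x,y\in\T$, put $\epsilon(x,y)=1$ or $-1$ according as $y$ lies on the positive or on the negative side of $x$. Let $[[x,y]]$ consist of $x$, $y$ and the points separating them, ordered from $x$ to $y$. This set is a finite succession of compact arcs, possibly reduced to points. The last point $p$ of each arc and the first point $q$ of the next are not separated in $\T$, and the direction of travel is reversed there \cite{bar1998}, \cite[section 3]{rss2003}. Call $(p,q)$ a \emph{cusp}. Thus $[[x,y]]$ is a complete ordered set, whose pairs of consecutive points are its cusps.

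As $x,y$ range over $\ell(S)$, countably many points $p$ occur in cusps. Give them independent labels $\xi_p$, uniform in $[0,1]$, and put
$$h(x,y)=\frac{\epsilon(x,y)-\epsilon(y,x)}2+\sum_{(p,q)}{\rm sign}(\xi_q-\xi_p),$$
the sum being over the cusps of $[[x,y]]$. The first term is $\pm1$ or $0$ according as the number of cusps is even or odd. Hence $h$ is almost surely odd. It is antisymmetric, and $h(x,y)=1$ if a positive arc leads from $x$ to $y$. We claim that, for distinct $x,y,z$,
\begin{equation}\label{defect_eq}
h(x,y)+h(y,z)+h(z,x)=\pm1.
\end{equation}

Suppose that one of the three points, say $y$, separates the other two. Then the contributions of the cusps cancel, and the remaining terms add up to $(\epsilon(y,z)-\epsilon(y,x))/2=\pm1$.

Otherwise, the terms in $\epsilon$ cancel. Let $R_x$ consist of $x$ and the points separating it from both $y$ and $z$, and define $R_y$, $R_z$ likewise. Then $[[x,y]]$ is $R_x$ followed by $R_y$ reversed, and similarly for the other pairs. The cusps inside the three sets cancel. By completeness, at least two of the three sets have a last point, starting from $x$, $y$, $z$ respectively. The junction of two of them is a cusp exactly when both have a last point. So there remains either one cusp, or three cusps $(p,q)$, $(q,q')$, $(q',p)$. In both cases the sum is $\pm1$.

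By \eqref{defect_eq}, the relation $h(x,y)>0$ is transitive, so it is a total order on $\ell(S)$. Pull it back to $S$, and break the ties with further independent labels.
\end{proof}

\subsection{Triangular operators}

\begin{lem}\label{triangular_lem}
Let $S$ be a free $\Pi$-set with finitely many orbits, endowed with a random total order of invariant law. Let $A$ be a bounded equivariant operator on $\ell^2(S)$. Assume that almost surely, for every $\sigma\in S$, the vector $A\sigma-\sigma$ is supported in $\{\tau>\sigma\}$. Then $A$ is injective.
\end{lem}

\begin{proof}
Let $R_\sigma$ be the closed span of the $A\tau$ for $\tau>\sigma$. Let $w_\sigma$ be the component of $A\sigma$ orthogonal to $R_\sigma$. Its coefficient at $\sigma$ is $1$, so it is nonzero. For $\tau>\sigma$ we have $w_\tau\in R_\sigma$. Hence the vectors $u_\sigma=w_\sigma/\|w_\sigma\|$ form a random orthonormal family in the closure $R$ of the image of $A$.

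Let $S_0\subset S$ be a set of representatives of the orbits, and let $\pi_R$ be the projection onto $R$. The expectation ${\bf E}\,|\langle u_\sigma,\tau\rangle|^2$ is invariant under the diagonal action of $\Pi$. With Bessel's inequality, this gives
\begin{align*}
\dim_\Pi R=\sum_{\tau\in S_0}\|\pi_R\tau\|^2
&\ge\sum_{\tau\in S_0}\sum_{\sigma\in S}{\bf E}\,|\langle u_\sigma,\tau\rangle|^2\\
&=\sum_{\sigma\in S_0}\sum_{\tau\in S}{\bf E}\,|\langle u_\sigma,\tau\rangle|^2=|S_0|.
\end{align*}
So $\ker A$ has dimension $0$, and is null.
\end{proof}

\subsection{End of the proof of theorem B}

A vector field positively transverse to the foliation points inward along $\partial D$, so it generates a semi-flow. Let $f$ be its time-one map. Then $D'=f(D)$ lies in $Int(D)$, is a deformation retract of $D$, and is invariant under the semi-flow.

Triangulate $D'$, and lift the triangulation to $\hat D$. For every simplex $\sigma$, let $\ell(\sigma)\in\T$ be the leaf through its barycenter $b_\sigma$. Lift $f$ to $\hat D$ along the semi-flow. Cellular approximation provides an equivariant chain map $\Phi$, equivariantly homotopic to the identity, such that $\Phi\sigma$ is carried by the smallest subcomplex containing $f(\sigma)$.

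If the triangulation is fine, then for every simplex $\tau$ occurring in $\Phi\sigma$, the point $b_\tau$ is close to $f(b_\sigma)$, uniformly in $\sigma$. A positive transversal then leads from $b_\sigma$ to $b_\tau$. By lemmas \ref{order_lem} and \ref{triangular_lem}, the operator $1-\Phi$ is injective on the $\ell^2$-chains of each degree. Being null-homotopic, it maps cycles to boundaries. So the closed space of boundaries has the same von Neumann dimension as the space of cycles. That is, all the $L^2$-Betti numbers of $(\hat D;\Pi)$ vanish.

By Poincar\'e--Lefschetz duality, so do those of the pair $(\hat D,\partial\hat D)$. By the weakly exact homology sequence, so do those of $\partial\hat D$. Finally, $L^2$-Betti numbers are unchanged by induction from a subgroup. (For these three facts, see \cite[theorems 1.21 and 1.35]{luc2002}.) In view of lemma \ref{covering_lem}, theorem B is proved.\qed

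\section{Proof of theorems A and C}

All the gluings in this section are smooth along the leaves and are given transversely by elements of $G$. So they respect the differentiability class.

\subsection{Completing a partial realization}

The next proposition reduces the problem to the essential orbits. For $n=3$ and $X$ empty, it is \cite[theorem A]{mei2016}. The surgery is the one invented there, arranged so that no singularity appears.

\begin{pro}\label{completion_pro}
Let $G$ be compactly generated, and let $n\ge3$. Suppose that some compact oriented $G$-foliated $n$-manifold $X$ is faithful over every essential orbit. Then $G$ is realizable by a compact oriented $n$-manifold without transverse boundary.
\end{pro}

\begin{proof}
\emph{First step: the missing generators.} The orbits which have a leaf over them form an open set containing $E$, and some compact subset of $T$ meets every orbit. So, after adding to $X$ finitely many components $\S^{n-1}\times C$, where $C$ is a circuit, every orbit has a leaf over it. Nothing has been added over $E$.

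We may now take for $T$ a transversal made of finitely many small arcs of $X$, with a relatively compact open subset $T'$ meeting every leaf. Let $H\subset G$ be the holonomy pseudo-group of $X$. Then $G$ is generated by $H$ and finitely many extendable elements.

Let $g$ be one of them, and let $x$ lie in the compact closure of $Dom(g)$. If $x\in E$, then $\bar g$ belongs to $H$ near $x$, by faithfulness. If $x\notin E$, a neighborhood of $x$ is an arc of a circuit. By compactness, $G$ is generated by $H$ and finitely many elements $g_j\vert Int(J_j)$ of the following kind: $J_j$ is a compact interval, $g_j\in G$ is defined on a slightly larger interval $\hat J_j$, and $\hat J_j$ is identified with an arc of a circuit $C_j$.

\smallbreak
\emph{Second step: tubes over the $J_j$.} Put $B=\D^{n-1}$. Choose foliated boxes
$$\beta_j,\ \beta'_j:B\times\hat J_j\to X,$$
disjoint from one another and from $T$, running parallel to the arcs $\hat J_j$ and $g_j(\hat J_j)$. Their transverse coordinates at $(b,x)$ are $x$ and $g_j(x)$ respectively. We let $\beta_j$ preserve the orientation and $\beta'_j$ reverse it.

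Remove from $X$ the images of $Int(B)\times J_j$ under $\beta_j$ and $\beta_j'$. Remove also the images of $\partial B\times x$, for each end $x$ of $J_j$ which is not in $\partial T$. Identify the remaining points $\beta_j(b,x)$ and $\beta'_j(b,x)$, for $b\in\partial B$ and $x\in J_j$. We obtain a $G$-foliated manifold $X_1$, in general not compact.

Since the leaves have dimension at least $2$, leafwise paths in $X$ can go around the boxes. So the holonomy pseudo-group of $X_1$ contains $H$. It also contains each $g_j\vert Int(J_j)$. Hence it is $G$.

\smallbreak
\emph{Third step: closing the tubes.} Put $K_j=C_j\setminus J_j$. There are transverse maps $c_j,c'_j:K_j\to X_1$, compatible with the transverse coordinates, which coincide near $J_j$ with $\beta_j(0,\cdot)$ and $\beta'_j(0,\cdot)$ respectively. To build them, cover $K_j$ by finitely many overlapping arcs and lift each arc to $X_1$, using the prescribed lifts near $J_j$. Two consecutive lifts differ by a germ of $G$. This germ is the holonomy of a leafwise path in $X_1$, and we join the two lifts by crossing diagonally a thin fence along this path.

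Since $n\ge3$, a leafwise perturbation makes all the $c_j$, $c'_j$ embedded, pairwise disjoint, and disjoint from $T$. Thicken them into disjoint foliated boxes $B\times K_j\to X_1$ which coincide with $\beta_j$, resp. $\beta'_j$, very near $J_j$. This is possible because the middle parts of the arcs are compact in $X_1$, so that they stay away from the removed disks, and because the orientations at the two ends agree.

Remove the images of $Int(B)\times K_j$, and identify the two copies of $\partial B\times K_j$. Put back the spheres $\partial B\times x$ removed in the second step, identified in pairs. Near such a sphere, we have just removed $Int(B)\times\hat J_j$ from the two boxes $\beta_j$, $\beta'_j$ and glued along $\partial B\times\hat J_j$. So the result is a compact oriented $G$-foliated manifold. Its holonomy pseudo-group contains that of $X_1$, since paths can again go around the boxes. Hence it is $G$.
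\end{proof}

\subsection{Local models}

Consider a point of $E$ which is isolated in $E$, and take it as the origin $0$ of a local coordinate. In this paragraph, an \emph{interval} is a compact connected neighborhood of $0$ in $T$. Its \emph{ends} are its endpoints other than $0$.

Let $g_0,\dots,g_m\in G$ fix $0$, and let their germs generate $G_0$. Consider a word $\lambda=s_p\cdots s_1$ in the $g_i^{\pm1}$, with partial products $\gamma_l=s_l\cdots s_1$ and $\gamma_0=id$. We call $\lambda$ a \emph{relator on} an interval $I$ if all the $\gamma_l$ are defined near $I$, and $\gamma_p=id$ there. The \emph{position} of the letter $s_l=g_i^{\pm1}$ is the map $\gamma_{l-1}$ if the sign is $+$, and $\gamma_l$ if it is $-$. It sends $I$ to the part of $Dom(g_i)$ used by this letter.

\begin{dfn}\label{collapsible_dfn}
The isotropy group $G_0$ is \emph{collapsible} if there are such generators, intervals $J_i\subset Dom(g_i)$ $(0\le i\le m)$, and relators $\lambda_k$ on intervals $I_k$ $(1\le k\le m)$, with the following properties. Here $V$ denotes the interior of $J_0\cap g_0(J_0)$.
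\begin{enumerate}
\item $g_0$ moves the ends of $J_0$, and $0$ is the only essential point of $J_0\cup g_0(J_0)$.
\item For $k\ge1$, the intervals $J_k$, $g_k(J_k)$, and the images of $I_k$ under the partial products of $\lambda_k$, are contained in $V$.
\item The position of each letter $g_i^{\pm1}$ of $\lambda_k$ with $i\ge1$ sends $I_k$ into $J_i$.
\item For each end of $I_k$, exactly one of the letters in {\rm(3)} has a position sending this end to an end of $J_i$. For this letter, $i=k$.
\end{enumerate}
\end{dfn}

\begin{pro}\label{model_pro}
If $G_0$ is collapsible, there is a compact oriented $G$-foliated $4$-manifold which is faithful over $G(0)$ and has no leaf over any other essential orbit.
\end{pro}

\begin{proof}
We first build a $4$-dimensional handlebody. Let $W_0=\S^1\times\D^3$, where $\S^1$ is $[0,1]$ with its endpoints identified. Crossing the seam $\{1\}\times\D^3$ will stand for the letter $g_0$. Attach to $W_0$ orientable $1$-handles $H_1,\dots,H_m$, away from the seam. In the boundary of the result, which is a $3$-manifold, choose disjoint embedded circles $c_1,\dots,c_m$, such that $c_k$ crosses the seam and runs over the handles as spelled by $\lambda_k$. Attach a $2$-handle $H'_k$ along $c_k$, with any framing, and call $W$ the result. The handles are attached with flared collars, so that no corner appears. Seen from $\partial W$, all the handles have index at least $2$. So $\partial W$ is connected, and $\pi_1\partial W\to\pi_1W$ is onto.

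Next we build a foliated $5$-manifold over $W$. In the suspension of $g_0$, where $(1,x)$ is identified with $(0,g_0(x))$, each end $b$ of $J_0$ gives a closed transversal running monotonically from $(0,g_0(b))$ to $(1,b)$. These curves (together with the compact leaf, if $0\in\partial T$) bound an annulus $A$ containing $[0,1]\times V$. Let $Y_0=A\times\D^3$, with the corners along the closed transversals rounded leafwise.

Attach to $Y_0$ the bands $H_k\times J_k$, by the identity of $J_k$ at the first foot and by $g_k$ at the second. Then attach the bands $H'_k\times I_k$, following the holonomy along $c_k$. These attachments are possible by (2) and (3), and because $\lambda_k$ is a relator on $I_k$. The attaching regions of the $H'_k\times I_k$ are embedded and disjoint, since they lie over those of the $H'_k$. We get a compact foliated space $Y$. Its part at the transverse coordinate $0$ is $W$. Apart from $W$ when $0\in\partial T$, its boundary is transverse to the leaves everywhere except on the end faces of the bands.

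We now get rid of these faces. Let $x$ be an end of $I_k$, and let $x'$ be the end of $J_k$ on the same side. By (4), the attaching circle of $H'_k\times x$ runs exactly once over $H_k\times x'$. Still by (4), it meets no other end face, and no other $2$-handle runs over $H_k\times x'$. So the sets
$$F=(H_k\times x')\cup(H'_k\times x)$$
are contractible and pairwise disjoint, and they account for all the end faces.

Let $U$ be a small compact neighborhood of $F$ in its leaf, and let $U'$ be the closure of $U\setminus F$. There is no holonomy on $U$, and a neighborhood of $F$ in $Y$ has the form
$$\big(U\times(-\delta,0]\big)\cup\big(U'\times[0,\delta)\big).$$
Now $U$ is obtained from $U'$ by attaching a cancelling pair of handles. So there is a diffeomorphism $U\to U'$ which is the identity near the frontier of $U$ in the leaf. Cut along the level $0$ of this neighborhood, and glue $U\times0$ back to $U'\times0$ by this diffeomorphism. The neighborhood becomes the product $U\times(-\delta,\delta)$, and the transverse coordinates are unchanged.

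After doing this for every $F$, the boundary of $Y$ is transverse to the leaves, except for $W$ when $0\in\partial T$. Let $X$ be the transverse boundary. It is a compact oriented $G$-foliated $4$-manifold. All its transverse coordinates take their values in $J_0\cup g_0(J_0)$. By (1), its only leaf over an essential orbit is $\partial W$. The holonomy group of this leaf is that of $W$, namely $G_0$.
\end{proof}

Taking the disjoint union of these models, and applying proposition \ref{completion_pro}, we get:

\begin{pro}\label{criterion_pro}
Let $G$ be compactly generated, with finitely many essential orbits, all of whose isotropy groups are collapsible. Then $G$ is realizable by a compact oriented $4$-manifold without transverse boundary.\qed
\end{pro}

\begin{proof}[Proof of theorem C]
Since $g_0$ is active, we can choose $J_0$ satisfying (1). Suppose that $J_0,\dots,J_{k-1}$ have been chosen. We have $g_kag_k^{-1}=b$ as germs, where $a$ and $b$ are words in $g_0,\dots,g_{k-1}$ and $a$ is active. Put $\lambda_k=g_k^{-1}b^{-1}g_ka$. The two letters $g_k^{\pm1}$ have positions $a$ and $id$.

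Choose $I_k$ with ends moved by $a$, and put $J_k=I_k\cup a(I_k)$. If $I_k$ is small enough, then $\lambda_k$ is a relator on it, (2) holds, and the positions of the letters $g_i^{\pm1}$ with $1\le i<k$ send $I_k$ into the interior of $J_i$. On each side, exactly one of $I_k$, $a(I_k)$ reaches the end of $J_k$. So (3) and (4) hold, and proposition \ref{criterion_pro} applies.
\end{proof}

Let us check the remark which follows theorem C. If an active germ $a$ lies in a commutative normal subgroup, take $g_0=a$. Then, for each generator $g$ of the group, list first $gag^{-1}$, which commutes with $a$, and next $g$. Moreover, an isolated essential orbit always has an active germ in its isotropy group. This follows from lemma \ref{essential_lem}(2), since a group is never the union of two proper subgroups.

\subsection{From series to relators}

In this paragraph $G$ is real analytic, $0$ is an essential point, and $\Gamma=G_0$. Fix a side of $0$, say the right one. Write $g\prec g'$ if $g(x)<g'(x)$ for all small $x>0$. By analyticity this is a bi-invariant total order on $\Gamma$. The germs $g\prec1$ are those which contract this side. The other side gives a second order, whose elements below $1$ are again the germs contracting that side.

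For a finite set $P$ of germs $\prec1$, let $P^*$ be the monoid that it generates. Let $\A\subset\Q((\Gamma))$ be the set of the series whose support is contained in $P^*g$, for some such $P$ and some $g\in\Gamma$.

\begin{lem}\label{grid_lem}
$\A$ is a division ring containing $\Q\Gamma$. Finitely many of its elements always admit a common pair $(P,g)$.
\end{lem}

\begin{proof}
If $g'\prec g$, then $P'^*g'\subset(P'\cup\{g'g^{-1}\})^*g$. This gives the second assertion and the stability under sums. For products,
$$P^*g\,P'^*g'\subset(P\cup gP'g^{-1})^*gg'.$$
Up to a scalar and a right factor in $\Gamma$, a nonzero element of $\A$ is $1-\phi$, where the support of $\phi$ consists of germs $wg\prec1$, with $w$ a word in $P$. By Higman's lemma \cite{hig1952}, the set of the words $w$ such that $wg\prec1$ has finitely many minimal elements $v$ for the subword order. Every other word $w$ of this set is obtained from some $v$ by inserting letters. So $wg$ is a product of conjugates $upu^{-1}$, where $p\in P$ and $u$ is a prefix of $v$, followed by $vg$. The germs $upu^{-1}$ and $vg$ form a finite set $P'$, and are all $\prec1$. Hence $(1-\phi)^{-1}=\sum_n\phi^n$ is supported in $P'^*$.
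\end{proof}

\begin{lem}\label{relator_lem}
Assume that $\bun(\Gamma)=0$. Let $g_0\neq1$, $g_1,\dots,g_m$ generate $\Gamma$, and let $V$ be an open interval containing $0$ on which all the $g_i^{\pm1}$ are defined. Then, for every small enough $x>0$ and every $k\ge1$, there is a word $\lambda$ with the following properties.
\begin{itemize}
\item Its partial products are defined on $[0,x]$ and send it into $V$, and the full product is the identity there.
\item Its first letter $s_1$ is $g_k$.
\item The position of every other letter $g_i^{\pm1}$ with $i\ge1$ sends $[0,x]$ into $[0,x/2]$.
\end{itemize}
If the orders given by the two sides of $0$ coincide, the same holds with the intervals $[-x,x]$ and $[-x/2,x/2]$.
\end{lem}

\begin{proof}
Take the cycles $z_j=\sum_ie_ia_{ij}$ of lemma \ref{rank_lem}. By lemma \ref{grid_lem}, the inverse $(b_{jk})$ of the matrix $(a_{ij})_{i,j\ge1}$ has its entries in $\A$, with supports in a common set $P^*g$. Let $\Sigma\subset\Gamma$ be the finite set formed by the supports of all the $a_{ij}$, including $i=0$, and by their left translates under the $g_i$.

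Choose $y>0$ so small that each $p\in P$ is analytic on $[0,y]$ with $p(u)<u$ for $0<u\le y$, and that each $\alpha\in\Sigma$ is analytic on $[0,y]$ and sends it into $V$. Take $x$ so small that $g$ is analytic on $[0,x]$ with $g([0,x])\subset[0,y]$, and that $[0,x]$ and its images under the $g_k$ lie in $V$. Then every germ $\alpha wg$, with $\alpha\in\Sigma$ and $w\in P^*$, extends analytically to $[0,x]$ and sends it into $V$.

The function $\mu=\max_{p\in P}p$ is increasing, continuous, and has no fixed point in $(0,y]$. So $\mu^n(y)\to0$. (We may assume $P$ nonempty.) Hence there is $n$ such that
\begin{equation}\label{low_eq}
\alpha wg([0,x])\subset[0,x/2]
\end{equation}
for every $\alpha\in\Sigma$ and every word $w$ in $P$ of length at least $n$.

Write $b_{jk}=b'_{jk}+b''_{jk}$, where $b'_{jk}\in\Q\Gamma$ collects the terms $wg$ for which $w$ can be written with fewer than $n$ letters. The chain
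$$z=\sum_jz_jb'_{jk}$$
is a finite cycle. All the endpoints of its edges have the form $\alpha wg$. For $i\ge1$, its coefficient of $e_i$ is
$$\sum_ja_{ij}b'_{jk}=\delta_{ik}-\sum_ja_{ij}b''_{jk}.$$
Every germ in the support of the last sum satisfies \eqref{low_eq}, and in particular differs from $1$. So the edge $e_k$, from $1$ to $g_k$, occurs in $z$ with coefficient $1$. For every other edge $e_i\gamma$ of $z$ with $i\ge1$, we have $\gamma([0,x])\subset[0,x/2]$.

The support of a finite cycle has no separating edge. So there is a loop in this support which starts with $e_k$ and does not use this edge again. Let $\lambda$ be the word read along it. Its partial products, as germs, are the successive vertices of the loop. The position of a letter is the germ $\gamma$ of the corresponding edge $e_i\gamma$. Each vertex extends analytically to $[0,x]$ with values in $V$. By induction on $l$ and by the identity theorem, the $l$-th partial product is defined on $[0,x]$ and equals this extension. The three properties follow.

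If the two orders coincide, the elements of $P$ contract both sides, and the same argument applies on symmetric intervals.
\end{proof}

\begin{pro}\label{analytic_pro}
If $\bun(\Gamma)=0$, then $\Gamma$ is collapsible.
\end{pro}

\begin{proof}
By lemma \ref{essential_lem}, $\Gamma$ is nontrivial and finitely generated, and $0$ is isolated in $E$. Given generators with $g_0\ne1$, every small enough $J_0$ satisfies (1) of definition \ref{collapsible_dfn}. We take it so small that $g_0$ has no fixed point other than $0$ in $J_0\cup g_0(J_0)$, and that all the $g_i^{\pm1}$ are defined on $V$.

Suppose that $0\in\partial T$, or that the two orders coincide. Then we take $I_k=J_k=[0,x]$, resp. $[-x,x]$, with the same small $x$ for all $k$, and we take for $\lambda_k$ the word given by lemma \ref{relator_lem}. Properties (2) to (4) hold.

Otherwise, some element of $\Gamma$ contracts the right side and expands the left one. We choose this element as $g_0$. Apply lemma \ref{relator_lem} on each side, with the order of that side. We get $x^-<0<x^+$, and words $\lambda_k^-$, $\lambda_k^+$. For a large integer $n$, put
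$$\lambda_k=g_0^{-n}\,\lambda_k^-\,g_0^n\,\lambda_k^+,\qquad I_k=[g_0^{-n}(x^-),x^+],\qquad J_k=[x^-,x^+].$$
The subword $\lambda_k^+$ operates on $I_k$, whose left part is arbitrarily short. The subword $\lambda_k^-$ operates on $g_0^n(I_k)=[x^-,g_0^n(x^+)]$, whose right part is arbitrarily short. On these short parts, the two words are defined, are the identity, and keep all the points close to $0$. The intermediate intervals $g_0^l(I_k)$, $0\le l\le n$, lie in $J_k$. So (2) and (3) hold. Among the letters considered in (4), only the first letter of $\lambda_k^+$ reaches $x^+$, and only the first letter of $\lambda^-_k$ reaches $x^-$. So (4) holds too.
\end{proof}

\subsection{End of the proof of theorem A}

That (3) implies (2) follows from lemma \ref{essential_lem}(3) and propositions \ref{analytic_pro} and \ref{criterion_pro}. That (2) implies (1) is trivial.

Assume (1). Then $G$ is compactly generated, by Haefliger's theorem. Let $M$ be a realization without transverse boundary, and let $L$ be the leaf corresponding to an essential orbit $G(t)$. No closed transversal meets $L$, and no transversal with both ends on $\partial M$ does. After reversing the transverse orientation if necessary, $L$ has a positive side in $M$, and no positive transversal leads from $L$ to $\partial M$.

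Let $\Omega$ be the set of the endpoints of the positive transverse arcs issued from $L$. It is open, saturated, and disjoint from $L$. In each foliated box, it contains with any point all the plaques above this point. So its closure $D$ is a compact connected manifold bounded by leaves, among which $L$, and the transverse orientation points inward along $\partial D$.

By analyticity, there is no one-sided holonomy, and the holonomy group of $L$ in $D$ is isomorphic to $G_t$. Theorem B shows that the first $L^2$-Betti number of the holonomy covering of $L$ is zero. This covering is connected, with group $G_t$, so this number is an upper bound for $\bun(G_t)$. Thus (3) holds.\qed

\subsection{Examples, and proof of the corollaries}\label{examples_sbs}

Let $\Gamma\neq1$ be a finitely generated group of analytic diffeomorphisms of the circle $\R/\Z$, preserving the orientation and fixing $0$. Choose $f\in\Gamma\setminus\{1\}$, and $\epsilon<1/2$ such that $f$ has no fixed point in $\{0<|x|\le\epsilon\}$. Let
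$$T=S_-\sqcup(-\epsilon,\epsilon)\sqcup S_+,$$
where $S_\pm$ are two copies of the circle. There is an obvious local diffeomorphism $T\to\R/\Z$. Partition $T$ into
$$S_-\sqcup(-\epsilon,0),\qquad\{0\},\qquad(0,\epsilon)\sqcup S_+.$$
Let $G(\Gamma)$ be the pseudo-group of the local transformations of $T$ which preserve each of these three sets and locally lift elements of $\Gamma$.

\begin{pro}\label{example_pro}
$G(\Gamma)$ is real analytic and compactly generated. It is realizable if and only if $\bun(\Gamma)=0$.
\end{pro}

\begin{proof}
Let $T'=S_-\sqcup(-\epsilon/2,\epsilon/2)\sqcup S_+$. Consider the following extendable elements of $G(\Gamma)\vert T'$:
\begin{itemize}
\item the generators of $\Gamma$, on $S_-$, on $S_+$, and on a small neighborhood of $0$ in the interval;
\item the restriction of $f$ to the interval $(-\epsilon/2,\epsilon/2)$;
\item the inclusions of $\{\eta<\pm x<\epsilon/2\}$ into $S_\pm$, where $\eta>0$ is so small that each of these two sets contains a fundamental domain for $f$.
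\end{itemize}
They generate all the germs at $0$, and all the germs between two points of the same circle. They also carry every other point of $T'$ into a circle. Hence they generate $G(\Gamma)\vert T'$.

Every orbit except $\{0\}$ meets a circle, so it is not essential. The orbit $\{0\}$ is essential, because a positive chain which enters $(0,\epsilon)\sqcup S_+$ never leaves it. Its isotropy group is isomorphic to $\Gamma$, by analyticity. We conclude by theorem A.
\end{proof}

\begin{proof}[Proof of corollary \ref{counter_cor}]
A free group of rank $2$ has $\bun=1$. So it suffices to find such a group $\Gamma$, which a standard Baire argument provides.

Consider the Banach space of the bounded $1$-periodic holomorphic functions $u$ on a fixed strip around $\R$, which are real on $\R$ and vanish at $0$. Those with $u'>-1$ on $\R$ form an open convex set $\mathcal O$. For a nontrivial reduced word $w$, the pairs $(u,v)\in\mathcal O^2$ such that $w(id+u,id+v)=id$ form a closed set. It is a proper subset, because the free group acts faithfully on $[0,1]$ by increasing homeomorphisms, and these are uniform limits of elements of $id+\mathcal O$. It has empty interior, because $w(id+u,id+v)(x)$ is analytic along every segment of $\mathcal O^2$. Hence a generic pair generates a free group.
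\end{proof}

\begin{proof}[Proof of corollary \ref{free_cor}]
Let $g_0\ne1$, $g_1,\dots,g_m$ generate an essential isotropy group. Suppose that no pair $g_0,g_k$ freely generates a free group. Then for each $k\ge1$ there is a nonzero cycle $e_0a_{0k}+e_ka_{kk}$. We have $a_{kk}\neq0$, since $g_0-1$ is not a zero divisor. By lemma \ref{rank_lem}, $\bun$ vanishes. This proves the first assertion, and also the last one, in view of theorem A. The isotropy groups of a projective pseudo-group embed into the affine group of the line, so they are solvable.
\end{proof}

For instance, let $\Gamma$ be generated by $x\mapsto2x$ and $x\mapsto x+1$, acting on the projective line with the fixed point $\infty$. Then $G(\Gamma)$ is realizable in dimension $4$. By \cite[theorem B]{mei2016}, it is not realizable in dimension $3$.

\end{document}
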